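\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
\def\rr{\mathbb{R}}
\def\GG{\mathcal{G}}

\begin{document}

\title{On the scattering of geodesics in the near-equality case\\ of the Positive Mass Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An asymptotically flat manifold with nonnegative scalar curvature and small mass is known to be close to Euclidean space as a metric space, once a suitable region has been cut out. We prove that mass controls the geodesic flow, with nothing cut out. In every dimension $n\geq4$, the geodesics that come in from infinity and are captured, or deflected by more than an angle $\theta$, have total cross-section at most $C(n)(m/\theta^2)^{(n-1)/(n-2)}$. No symmetry, spin structure, further curvature bound, or bound on the size of the curved region is assumed, and the exponents are optimal. In dimension three the statement is false: an arbitrarily small mass can reverse a beam of arbitrarily large cross-section. There we prove the optimal substitute, a bound of order $m^{3/2}R^{1/2}$ for a system of size $R$. Finally, for light rays in static spacetimes satisfying the null energy condition, we prove the stronger bound $C(n)(m/\theta)^{(n-1)/(n-2)}$ for all $n\geq3$. Up to a constant, no static system scatters more light than the Schwarzschild black hole of the same mass.
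\end{abstract}

\section{Introduction}

The Positive Mass Theorem says that an isolated gravitational system has nonnegative mass, and that the mass vanishes only for Euclidean space. It is due to R.~Schoen and S.-T.~Yau \cite{SY79} in low dimensions and to E.~Witten \cite{Wit} for spin manifolds, and it is now known in all dimensions \cite{BW,KWW}. In practice one detects a mass by the deflection of the trajectories that pass it. This paper asks how much deflection a given mass can cause. We begin with the setting and with what is known when the mass is small.

\begin{defin}
Let $n\geq3$. A connected Riemannian manifold $(M^n,g)$ is \emph{asymptotically flat} if its scalar curvature is integrable and the complement of a compact set consists of finitely many \emph{ends}, each identified with the exterior of a ball in $\rr^n$, on which
$$g_{ij}-\delta_{ij}=O_3(r^{-p}),\qquad r=|x|,\qquad p>\frac{n-2}{2}.$$
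Here $O_k(r^{s})$ denotes a quantity whose derivatives of order $j\leq k$ are $O(r^{s-j})$. Decreasing $p$, we always take $p<(n-1)/2$. We single out one end $E$. Its \emph{mass} is
$$m=\frac{1}{2(n-1)\omega}\lim_{\lambda\to\infty}\int_{S_\lambda}(g_{ij,j}-g_{jj,i})\nu^i\,dA,$$
where $S_\lambda=\{r=\lambda\}\subset E$, $\nu$ is the outward normal, and $\omega$ is the area of the unit $(n-1)$-sphere.
\end{defin}

\begin{thm}[Positive Mass Theorem]\label{pmt}
A complete asymptotically flat manifold with nonnegative scalar curvature has $m\geq0$. For this it suffices that $g-\delta$ decay at the stated rate in weighted $C^{2,\alpha}$.
\end{thm}

D.~Lee \cite{Lee} studied the near-equality case for metrics that are harmonically flat outside a ball of radius $R$. He showed that if $m/R^{n-2}$ is small, then the metric is nearly Euclidean outside a larger ball, and he asked how the hypotheses could be relaxed. Inside the ball there may be deep wells \cite{LS} or other ends, and G.~Huisken and T.~Ilmanen \cite{HI} proposed cutting out a region with small boundary area. C.~Dong and A.~Song \cite{DS} proved for $n=3$ that what remains converges to $\rr^n$ in the measured Gromov--Hausdorff sense as $m\to0$. G.~Wang and Y.~Zhang \cite{WZ} recently proved this for all $n$. Convergence without excision is known under extra hypotheses, such as symmetry \cite{LS} or a lower Ricci bound \cite{KKL}. See \cite{Sor} for a survey, and for the question of which notion of convergence best expresses stability.

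The theorems of \cite{DS,WZ} compare $g$ with $\delta$ at order zero. Geodesics depend on first derivatives of $g$, and their errors accumulate over arbitrarily long distances. We measure these errors as in scattering theory.

\begin{defin}
A unit speed geodesic $\gamma$ is \emph{incoming} if it tends to infinity in $E$ as $t\to-\infty$. Let $\GG$ be the set of incoming geodesics, modulo translation of $t$. We say that $\gamma\in\GG$ is \emph{captured} if it does not tend to infinity in $E$ as $t\to+\infty$, and then we put $\Theta(\gamma)=\pi$. Otherwise parallel transport along $\gamma$ from $-\infty$ to $+\infty$ defines a matrix $P\in O(n)$, and $\Theta(\gamma)$ is the largest angle between $v$ and $Pv$ for $v\neq0$. In particular, $\Theta(\gamma)$ is at least the angle through which $\gamma$ is deflected.

For large $\lambda$, the incoming geodesics that enter $S_\lambda$ correspond to the inward unit vectors $v$ along $S_\lambda$. The \emph{cross-section} is the measure $\sigma$ on $\GG$ given on these by $\omega^{-1}|\langle v,\nu\rangle|\,dv\,dA$, computed in the metric $g$.
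\end{defin}

These definitions make sense because $\nabla^2r^2\geq g$ for large $r$. Thus a geodesic enters $S_\lambda$ at most once, and along a ray going to infinity $r$ grows linearly and the Christoffel symbols are integrable. By Liouville's theorem, $\sigma$ does not depend on $\lambda$. It is the usual cross-section, averaged over incoming directions. For example, the lines in $\rr^3$ that meet a ball of radius $b$ have cross-section $\pi b^2$.

\begin{thm}[Main Theorem]\label{main}
Let $n\geq4$, and let $(M^n,g)$ be a complete asymptotically flat manifold with nonnegative scalar curvature. Then for $0<\theta\leq1$,
$$\sigma\{\Theta>\theta\}\leq C\left(\frac{m}{\theta^2}\right)^{\frac{n-1}{n-2}},$$
where $C$ depends only on $n$. More precisely, there is a smooth map $u:M\to\rr^n$, asymptotic to the coordinates of $E$, such that the incoming geodesics with $\int_\gamma|\nabla^2u|\,dt>\theta$ satisfy the same bound.
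\end{thm}

Hence, along any sequence of such manifolds with $m\to0$, the deflection and the holonomy tend to zero in measure on the whole space of incoming geodesics, which has infinite measure. Outside a set of small cross-section, $u$ sends each entire geodesic to a curve of small total curvature. There is no excision and no auxiliary length scale. For all small $\theta$ and all $m>0$ the bound is attained up to a constant, as we show at the end of Section \ref{secmain}.

One can view the theorem as a Penrose inequality for scattering. When $n=3$, almost every captured geodesic crosses the outermost minimal surface, so the Riemannian Penrose inequality \cite{HI,Bray} bounds the cross-section for capture by $4\pi m^2$. One might therefore expect the Main Theorem to hold for $n=3$ as well. It does not, because a thin gravitational wave of very small mass can guide geodesics like an optical fiber.

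\begin{thm}\label{three}
Let $(M^3,g)$ be a complete asymptotically flat manifold with nonnegative scalar curvature, and let $0<\theta\leq1$.
\begin{enumerate}
\item[(a)] There is a smooth map $u:M\to\rr^3$, asymptotic to the coordinates of $E$ and independent of $\theta$, with the following property. Given $L>0$ with $L\geq m/\theta^2$, all $\gamma\in\GG$ outside a set of cross-section $Cm^{3/2}L^{1/2}\theta^{-3}$ escape capture, satisfy $\big||(u\circ\gamma)'|-1\big|\leq\theta$, and satisfy $\int_I|\nabla^2u|\,dt\leq\theta$ on every interval $I$ of length $L$. The constant $C$ is universal.
\item[(b)] Suppose that $m\leq R$, and that $|\partial^k(g-\delta)|\leq R^pr^{-p-k}$ in $E$ for all $r\geq R$ and $k\leq3$. Then
$$\sigma\{\Theta>\theta\}\leq C(p,\theta)\,m^{3/2}R^{1/2}.$$
\end{enumerate}
\end{thm}

By \cite[Lemma 2.3]{Lee}, part (b) applies to metrics with $m\leq R$ that are harmonically flat for $r\geq R$, after $R$ is multiplied by a constant.

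\begin{thm}\label{guide}
The exponent $3/2$ is optimal. There are complete metrics on $\rr^3$ with nonnegative scalar curvature, harmonically flat for $r\geq2$, with masses $m\to0$, in which a set of incoming geodesics of cross-section at least $cm^{3/2}$ is deflected by $\pi-o(1)$. After rescaling, the masses tend to zero while these cross-sections tend to infinity.
\end{thm}

These metrics converge to $\delta$ uniformly on $\rr^3$, so the phenomenon is invisible at order zero.

Our last result concerns actual light rays, and it holds in the physical dimension. By an \emph{asymptotically flat static spacetime} we mean a metric $-N^2dt^2+g$, where $(M^n,g)$ is complete and asymptotically flat, with one end and a compact, possibly empty, boundary. We require $N$ to be smooth on $M$ and positive in the interior, with $N=0$ and $dN\neq0$ on $\partial M$. At infinity we require
\begin{equation}\label{lapse}
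N=1+O_3(r^{-p}),\qquad \lim_{\lambda\to\infty}\int_{S_\lambda}\partial_\nu N\,dA=(n-2)\omega m,
\end{equation}
as is the case for asymptotically Schwarzschild spacetimes. Light rays project to geodesics of the \emph{optical metric} $N^{-2}g$, and we use this metric to define $\sigma$ and $\Theta$.

\begin{thm}\label{static}
Let $n\geq3$, and consider an asymptotically flat static spacetime whose Ricci tensor is nonnegative on null vectors. Then for $0<\theta\leq1$ its light rays satisfy
$$\sigma\{\Theta>\theta\}\leq C\left(\frac{m}{\theta}\right)^{\frac{n-1}{n-2}},$$
where $C$ depends only on $n$.
\end{thm}

For $n=3$, Einstein's deflection angle $4m/b$ gives a cross-section asymptotic to $16\pi m^2/\theta^2$ in the Schwarzschild spacetime. So Einstein's law is, up to a constant, a universal upper bound, even in the strong field regime. In particular, the mean area of the shadow of a static black hole is at most $Cm^2$. R.-Q.~Yang and H.~L\"u \cite{YL} conjectured a sharp bound of this kind, formulated using photon spheres, and proved it in spherical symmetry. We do not obtain sharp constants in any of our theorems.

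The proofs combine two estimates. The first bounds $\int|\nabla^2u|^2$ by the mass on the region where $u$ is nearly isometric. For nonnegative scalar curvature this is not new. It is due to Bray, Kazaras, Khuri, and Stern \cite{BKKS} for $n=3$, and to Wang and Zhang \cite{WZ} in general. We give the argument of \cite{WZ} in Appendix A, adapted to our weaker asymptotics. For static spacetimes we prove a stronger estimate in Section \ref{secstatic}. Integrating a Hessian bound over the geodesic flow is a familiar device in Ricci curvature \cite{Col}, but by itself it loses a factor of the length of the geodesics. Our second estimate removes this loss. It shows that a beam of nearly straight geodesics must spread out, whatever conjugate points it has. We deduce it from D.~Serre's compensated integrability \cite{Ser18}, which has been used to estimate densities in kinetic theory \cite{Ser19,ZW}.

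\section{Proof of Main Theorem}\label{secmain}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$. We use Liouville's theorem in the following form. If $\mathcal{U}$ is the set of unit vectors tangent to incoming geodesics, then for every measurable $F\geq0$,
\begin{equation}\label{liouville}
\int_{\GG}\int F(\gamma'(t))\,dt\,d\sigma(\gamma)=\frac1\omega\int_{\mathcal{U}}F\,dv\,dV.
\end{equation}

\begin{defin}
A smooth map $u:M\to\rr^n$ is \emph{admissible} if $u-x=O_2(r^{1-p})$ in $E$ and $u$ is bounded on $M\smallsetminus E$. We write $G(u)$ for the open set on which all singular values of $du$ lie in $(1/2,2)$. We do not assume that $u$ is injective there.
\end{defin}

\begin{lem}\label{straight}
Let $u$ be admissible, let $\gamma\in\GG$, and suppose that $\int_{-\infty}^\tau|\nabla^2u|\,dt\leq\theta\leq1/4$. Then the singular values of $du$ at $\gamma(t)$ lie in $[1-\theta,1+\theta]$ for $t\leq\tau$. If $\tau=\infty$, then $\gamma$ is not captured and $\Theta(\gamma)\leq2\theta$.
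\end{lem}

\begin{proof}
Let $X$ be a parallel unit field along $\gamma$. Then $\frac{d}{dt}du(X)=\nabla^2u(\gamma',X)$, and $du(X)$ tends to the unit vector $X(-\infty)$ as $t\to-\infty$. Hence $|du(X)-X(-\infty)|\leq\theta$ for $t\leq\tau$, which is the first claim. If $\tau=\infty$, the choice $X=\gamma'$ shows that $|u(\gamma(t))|\to\infty$, so $\gamma$ tends to infinity in $E$. Then $|X(+\infty)-X(-\infty)|\leq\theta$ for every $X$.
\end{proof}

The next lemma is proved in Appendix A. It is the only point in the proof of the Main Theorem where scalar curvature enters.

\begin{lem}[cf.\ \cite{WZ}]\label{hessian}
Let $n\geq3$, and let $(M^n,g)$ be complete and asymptotically flat with nonnegative scalar curvature. There are an admissible map $u$, with $du\to0$ at infinity in the ends other than $E$, and a smooth map $\varphi:M\to\rr^n$, with $\varphi^i-1=O_1(r^{-p})$ in $E$, such that
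$$\int_{\{|Y|<1/2\}}f^2\,dV\leq Cm,$$
where
$$f=|\nabla^2u|+|\nabla\varphi|,\qquad Y=\left(\langle\nabla u^i,\nabla u^j\rangle-\delta^{ij},\ \varphi^i-1\right)\in\rr^{n^2+n}.$$
Suppose also that $|\partial^k(g-\delta)|\leq r^{-p-k}$ in $E$ for $r\geq1$ and $k\leq3$. Then there are $r_p$ and $C_p$, depending only on $n$ and $p$, such that $|u|\leq C_pr$ and $|\nabla^2u|\leq C_pr^{-1-p}$ on $\{r\geq r_p\}\subset E$, and $|u|\leq C_pr_p$ on the rest of $M$.
\end{lem}

Note that $\{|Y|<1/2\}\subset G(u)$, and that $|\nabla Y|\leq Cf$ on this set.

\begin{defin}
A \emph{beam} for $u$ is a measurable set $A\subset\GG$ with $\sigma(A)<\infty$, together with a measurable choice of an open interval $I_\gamma$, possibly unbounded, for each $\gamma\in A$, such that
$$\gamma(I_\gamma)\subset G(u)\qquad\text{and}\qquad\int_{I_\gamma}|\nabla^2u|\,dt\leq1.$$
Let $\Omega_x$ be the set of unit vectors at $x$ of the form $\gamma'(t)$ with $\gamma\in A$ and $t\in I_\gamma$. The \emph{density} of the beam is $\rho(x)=|\Omega_x|/\omega$.
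\end{defin}

We have $0\leq\rho\leq1$, and by (\ref{liouville}), for every measurable $F\geq0$ on $M$,
\begin{equation}\label{density}
\int_A\int_{I_\gamma}F(\gamma(t))\,dt\,d\sigma=\int_MF\rho\,dV.
\end{equation}

\begin{lem}\label{beam}
For every $n\geq3$, the density of a beam satisfies
$$\int_M\rho^{\frac{n+2}{n-1}}\,dV\leq C\sigma(A)^{\frac{n}{n-1}}.$$
\end{lem}

The lengths of the intervals do not appear in this estimate. We first deduce the Main Theorem from it. By Lemma \ref{straight}, it is enough to bound the cross-section of $\{\gamma:\int_\gamma f\,dt>\theta\}$ when $\theta$ is below a dimensional constant. Let $A$ be a subset of this set with $\sigma(A)<\infty$. For $\gamma\in A$, let $I_\gamma=(-\infty,\tau)$, where $\tau$ is the first time at which $\int_{-\infty}^\tau f\,dt=\theta$. On $\gamma(I_\gamma)$ we have $|Y|\leq C\theta<1/2$, by Lemma \ref{straight} and integration of $\nabla\varphi$. So this is a beam, and its density vanishes outside $\{|Y|<1/2\}$.

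Since $n\geq4$, we have $\frac{n+2}{n-1}\leq2$, and therefore $\rho^2\leq\rho^{(n+2)/(n-1)}$. By (\ref{density}) and Lemmas \ref{hessian} and \ref{beam},
$$\theta\,\sigma(A)=\int_Mf\rho\,dV\leq(Cm)^{1/2}\left(\int_M\rho^2\,dV\right)^{1/2}\leq Cm^{1/2}\sigma(A)^{\frac{n}{2(n-1)}}.$$
Thus $\sigma(A)\leq C(m/\theta^2)^{(n-1)/(n-2)}$. Since $\GG$ is a countable union of sets of finite measure, the Main Theorem follows.

\begin{proof}[Proof of Lemma \ref{beam}]
We use the following theorem of Serre \cite{Ser18,Ser19}. If $T$ is an integrable, compactly supported field of positive semidefinite symmetric matrices on $\rr^n$, and its row-wise divergence is a measure of finite total mass $\|\Div T\|$, then
\begin{equation}\label{serre}
\int_{\rr^n}(\det T)^{\frac1{n-1}}\,dy\leq C\|\Div T\|^{\frac n{n-1}}.
\end{equation}

By monotone convergence, we may assume that the segments $\gamma(I_\gamma)$ have uniformly bounded length and lie in one compact set. For $x\in M$ and $y\in\rr^n$, put
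$$T_x=\frac1\omega\int_{\Omega_x}v\otimes v\,dv,\qquad T(y)=\sum_{x\in G(u),\ u(x)=y}\frac{du_x\,T_x\,du_x^*}{|\det du_x|}.$$
Write $\eta=u\circ\gamma$. The area formula and (\ref{liouville}) show that for every bounded continuous $\zeta$,
$$\int_{\rr^n}\zeta\,T\,dy=\int_A\int_{I_\gamma}\zeta(\eta)\,\eta'\otimes\eta'\,dt\,d\sigma.$$
In particular, $T$ is integrable and compactly supported. We have $|\eta'|\leq2$ and $\int_{I_\gamma}|\eta''|\,dt\leq1$, since $\eta''=\nabla^2u(\gamma',\gamma')$. For $\zeta\in C^1_c(\rr^n)$, integration by parts in $t$ therefore gives
$$\left|\int_{\rr^n}T\,\nabla\zeta\,dy\right|=\left|\int_A\int_{I_\gamma}(\zeta\circ\eta)'\,\eta'\,dt\,d\sigma\right|\leq5\,\sigma(A)\sup|\zeta|.$$
So $\|\Div T\|\leq5\sigma(A)$. By Minkowski's determinant inequality, $\det^{1/n}$ is superadditive on positive semidefinite matrices, and hence so is $\det^{1/(n-1)}$. The area formula and (\ref{serre}) now yield
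$$\int_M(\det T_x)^{\frac1{n-1}}\,dV\leq C\int_{\rr^n}(\det T)^{\frac1{n-1}}\,dy\leq C\sigma(A)^{\frac n{n-1}}.$$

It remains to show that $\det T_x\geq c\rho(x)^{n+2}$. Every bounded measurable set $K\subset\rr^n$ satisfies
$$\det\int_K\xi\otimes\xi\,d\xi\geq c|K|^{n+2}.$$
Indeed, both sides are invariant under $SL(n)$, so if $|K|>0$ we may assume that the matrix is a multiple of the identity. Its trace $\int_K|\xi|^2d\xi$ is at least that of the centered ball of the same volume, which is $c|K|^{(n+2)/n}$. We apply this to the cone $K=\{sv:0<s<1,\ v\in\Omega_x\}$. Its volume is $\omega\rho(x)/n$, and its matrix is $\omega T_x/(n+2)$.
\end{proof}

We now check that the Main Theorem is optimal. Fix a nonzero $\psi\geq0$ in $C_c^\infty(\rr^n)$, and let $h$ be the symmetric tensor whose only nonzero components are
$$h_{11}=(\Delta-\partial_2^2)\psi,\qquad h_{22}=-(\Delta-\partial_1^2)\psi.$$
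Then $h_{ij,ij}-\Delta\tr h=0$, so $\delta+sh$ has compactly supported scalar curvature of size $O(s^2)$. For small $s>0$, a conformal factor $1+O_2(s^2(1+r)^{2-n})$ makes it scalar-flat, with mass $O(s^2)$. By the geodesic equation, a geodesic that starts along a line $l$ with direction $v$ changes its velocity by
$$\frac s2\int_l\nabla\big(h(v,v)\big)\,dt+O(s^2).$$
The function $\int h_{22}\,dx_2=-(\partial_3^2+\cdots+\partial_n^2)\int\psi\,dx_2$ is not constant, so the leading term is nonzero on an open set of lines. Thus a fixed positive cross-section is deflected by more than $\theta=cs$, while $m\leq C\theta^2$. The mass is positive by the theorem, and rescaling gives it any prescribed value.

\section{The three-dimensional case}

When $n=3$, Lemma \ref{beam} controls $\rho$ in $L^{5/2}$ but not in $L^2$. We will need the following Sobolev inequality, which is valid for all $n\geq3$.

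\begin{lem}\label{sobolev}
If $\chi\geq0$ is Lipschitz with compact support in $G(u)$, then $\|\chi\|_{2n/(n-2)}\leq C\|\nabla\chi\|_2$.
\end{lem}

\begin{proof}
Let $\bar\chi(y)=\sum_{u(x)=y}\chi(x)$. Since $u$ is a local diffeomorphism on $G(u)$, a partition of unity shows that $\bar\chi$ is Lipschitz, with $\|\nabla\bar\chi\|_1\leq C\|\nabla\chi\|_1$. Also $\sum_{u(x)=y}\chi(x)^{n/(n-1)}\leq\bar\chi(y)^{n/(n-1)}$. The Euclidean Sobolev inequality therefore gives $\|\chi\|_{n/(n-1)}\leq C\|\nabla\chi\|_1$. Apply this to $\chi^{2(n-1)/(n-2)}$ and use the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Take $u$ and $Y$ from Lemma \ref{hessian}, and put $s=\theta/4$. Let $A_1$ be the set of incoming geodesics on which $|Y|$ reaches $s$. The function $\chi=\big(1-\frac2s\big||Y|-s\big|\big)_+$ has compact support in $\{|Y|<1/2\}$, because $Y\to0$ in $E$ and $du\to0$ in the other ends. Along each $\gamma\in A_1$ it rises from $0$ to $1$. By (\ref{liouville}) and Lemmas \ref{sobolev} and \ref{hessian},
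$$\sigma(A_1)\leq\int_M|\nabla\chi^4|\,dV\leq4\|\chi\|_6^3\,\|\nabla\chi\|_2\leq C\|\nabla\chi\|_2^4\leq C\frac{m^2}{\theta^4}\leq C\frac{m^{3/2}L^{1/2}}{\theta^3}.$$
A geodesic outside $A_1$ satisfies $\big||(u\circ\gamma)'|-1\big|\leq\theta$. It cannot go far into another end, so if it is captured it spends infinite time in a compact set. By (\ref{liouville}), such geodesics have measure zero.

Let $A$ be any set of finite measure consisting of geodesics outside $A_1$ for which $\int_I|\nabla^2u|\,dt>\theta$ on some interval $I$ of length $L$. After fixing measurable parametrizations, take the first such interval in an enumeration of those with rational left endpoint, and shorten it until the integral equals $\theta$. This defines a beam inside $\{|Y|<1/2\}$ with $\int\rho\,dV\leq L\sigma(A)$. By H\"older's inequality and Lemma \ref{beam},
$$\int\rho^2\leq\left(\int\rho^{5/2}\right)^{2/3}\left(\int\rho\right)^{1/3}\leq C\sigma(A)^{4/3}L^{1/3}.$$
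Hence
$$\theta^2\sigma(A)^2=\left(\int|\nabla^2u|\,\rho\,dV\right)^2\leq Cm\,\sigma(A)^{4/3}L^{1/3},$$
which proves (a).

For (b), scale so that $R=1$, and assume that $\theta\leq1/12$. Choose $\lambda=\lambda(p,\theta)\geq r_p$ so large that $\nabla^2r^2\geq g$ for $r\geq\lambda$ and
$$\int_0^\infty C_p\,(\lambda^2+t^2/2)^{-(1+p)/2}\,dt\leq\theta.$$
Apply (a) with $L=\max(5C_p\lambda,\theta^{-2})$, and let $\gamma$ lie outside the exceptional set. The times at which $\gamma$ is not in $\{r>\lambda\}\subset E$ form an interval $J$, possibly empty, on which $|u|\leq C_p\lambda$. Over any interval of length $L$ the curve $u\circ\gamma$ is displaced by at least $(1-2\theta)L>2C_p\lambda$. So $J$ is shorter than $L$, and it contributes at most $\theta$ to $\int_\gamma|\nabla^2u|\,dt$. The rest of $\gamma$ splits into two rays on which $r^2\geq\lambda^2+t^2/2$, and each contributes at most $\theta$. Lemma \ref{straight} gives $\Theta(\gamma)\leq6\theta$, and (b) follows upon renaming $\theta$.
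\end{proof}

\begin{proof}[Proof of Theorem \ref{guide}]
We place a wave of Brill's form \cite{Bri} along a half circle. Let $(s,\alpha,x_3)$ be cylindrical coordinates, let $w>0$ be small, and put $\xi=(s-1,x_3)/w$. Fix a smooth function $0\leq\eta(\xi)\leq4$ that is supported in $|\xi|<1$ and equals $4$ for $|\xi|\leq1/2$. Let $0\leq\chi(\alpha)\leq1$ be supported in $(0,\pi)$ and equal to $1$ on $[\sqrt w,\pi-\sqrt w]$, with $|\chi'|^2+|\chi''|\leq C/w$. Define
$$g_1=e^{-2\psi}(ds^2+dx_3^2)+e^{2\psi}s^2d\alpha^2,\qquad\psi=w\,\eta(\xi)\chi(\alpha).$$
To first order in $\psi$, the difference $g_1-\delta$ is $h=4\psi\,e_\alpha\otimes e_\alpha-2\psi\delta$, where $e_\alpha$ is the unit angular vector. We compute
$$h_{ij,ij}-\Delta\tr h=4\Div\Div(\psi\,e_\alpha\otimes e_\alpha)=4\left(s^{-2}\psi_{\alpha\alpha}-s^{-1}\psi_s\right)=O(1).$$
The remaining terms in the scalar curvature $R_1$ of $g_1$ are $O(|\psi||\partial^2\psi|+|\partial\psi|^2+w)=O(1)$. So $R_1$ is bounded independently of $w$, and it vanishes outside the tube $|\xi|<1$.

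Fix a smooth $\eta_1(\xi)\geq0$ that equals $1$ for $|\xi|\leq1$ and vanishes for $|\xi|\geq2$. Let $U$ solve $-\Delta U=K\eta_1$ on $\rr^3$ with $U\to1$, where $K$ is a constant. The Newton integral and interior estimates on balls of radius $w$ give
$$0\leq U-1\leq CKw^2\log\frac1w,\qquad|\partial U|\leq\frac{CKw}{1+r^2},\qquad|\partial^2U|\leq CK.$$
In the tube, $-8\Delta_{g_1}U+R_1U\geq8K-CKw-CU$. We fix $K$ so large that this is positive for all small $w$. Outside the tube, $g_1=\delta$ and $U$ is superharmonic. Hence $g=U^4g_1$ has nonnegative scalar curvature. It is harmonically flat for $r\geq2$, and its mass $m=\frac{K}{2\pi}\int\eta_1\,dx$ is comparable to $w^2$.

Consider the geodesics that pass through the disk $\{\alpha=\pi/2,\ |\xi|\leq1/2\}$ at an angle of at most $\sqrt w$ to $\partial_\alpha$. In the sector $\sqrt w\leq\alpha\leq\pi-\sqrt w$, the field $\partial_\alpha$ is Killing, with length $\Lambda=U^2e^\psi s$. So $J=g(\gamma',\partial_\alpha)$ is conserved there, and $J\leq\Lambda$. Initially,
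$$J\geq e^{4w}(1-w/2)\cos\sqrt w>1+2w,$$
whereas $\Lambda\leq1+2w$ on the wall $|\xi|=1$. These geodesics therefore stay in the tube while they are in the sector. Their angle to $\partial_\alpha$ remains $O(\sqrt w)$, since $\Lambda\leq1+Cw$ in the tube. So they traverse the whole sector.

The Christoffel symbols of $g$ are uniformly bounded. Within time $O(\sqrt w)$ of leaving the sector, such a geodesic thus enters the half-space $x_2<0$ with velocity $-e_2+O(\sqrt w)$. In this half-space $g=U^4\delta$, and the Christoffel symbols are $O(w/(1+r^2))$. It follows that the geodesic goes to infinity with final velocity $-e_2+O(\sqrt w)$. The same argument, backward in time, shows that it came from infinity with velocity $e_2+O(\sqrt w)$.

Each of these geodesics crosses the disk once. By Liouville's theorem their cross-section is $\omega^{-1}$ times their flux through it, which is at least $cw^2(\sqrt w)^2=cw^3\geq cm^{3/2}$. Multiplying lengths by $w^{-7/4}$ makes the mass $O(w^{1/4})$ and the cross-section at least $cw^{-1/2}$.
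\end{proof}

\section{The static case}\label{secstatic}

In this section we prove Theorem \ref{static}. Norms, derivatives, and volumes refer to the optical metric $\tilde g=N^{-2}g$. Put
$$F=-(n-1)\log N,\qquad\mathcal{L}=\Delta-\langle\nabla F,\nabla\,\cdot\,\rangle,\qquad d\mu=N^{n-1}dV,$$
so that $\mathcal{L}$ is symmetric with respect to $\mu$. The spacetime metric is $N^2(-dt^2+\tilde g)$. The conformal change formula for the Ricci tensor, evaluated on the null vectors $\partial_t+v$, turns the null energy condition into
$$S:=\ric_{\tilde g}+\nabla^2F+\frac{dF\otimes dF}{n-1}\geq0.$$
This reformulation is known; see \cite{BF}.

If $\partial M\neq\emptyset$, we replace $M$ by $\{N\geq N_0\}$ for a small $N_0>0$. With respect to the outward normal, the new boundary has second fundamental form $N^{-1}(\mathrm{II}_g+N^{-1}|dN|_g\,g)$, so it is strictly convex. Geodesics are stopped when they reach it.

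Let $u:M\to\rr^n$ solve $\mathcal{L}u=0$ with Neumann boundary conditions and $u-x=O_2(r^{1-p})$. It is constructed just as harmonic coordinates are in \cite{Bar}. The weight $1-p$ is not an integer and exceeds $2-n$, and $\mathcal{L}$ is surjective at this weight because decaying solutions of the homogeneous Neumann problem vanish. Since $du$ is singular on $\partial M$, the geodesics in Lemma \ref{straight} cannot reach $\partial M$. Lemmas \ref{straight}, \ref{beam}, and \ref{sobolev} use no curvature hypothesis, and so they apply unchanged. Define
$$Z^{ij}=\delta^{ij}-\langle\nabla u^i,\nabla u^j\rangle,\qquad z=\tr Z.$$
Since $\Delta u^i=\langle\nabla F,\nabla u^i\rangle$, the weighted Bochner formula reads
\begin{equation}\label{bochner}
-\tfrac12\mathcal{L}Z^{ij}=\langle\nabla^2u^i,\nabla^2u^j\rangle-\frac{\Delta u^i\,\Delta u^j}{n-1}+S^{ij},\qquad S^{ij}=S(\nabla u^i,\nabla u^j).
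\end{equation}

\begin{lem}\label{sign}
The matrix $Z$ is positive semidefinite everywhere, and
$$\lim_{\lambda\to\infty}\int_{S_\lambda}\partial_\nu z\,dA=-2n(n-1)\omega m.$$
\end{lem}

\begin{proof}
Let $w=a\cdot u$ for a unit vector $a\in\rr^n$. Where $\nabla w\neq0$, put $e=\nabla w/|\nabla w|$. Then $(n-1)|\nabla^2w|^2\geq(\Delta w-\nabla^2w(e,e))^2$ and $|\Delta w|\leq|\nabla F||\nabla w|$. So (\ref{bochner}) gives
$$\frac{n-1}2\,\mathcal{L}|\nabla w|^2\geq-2\,\Delta w\,\nabla^2w(e,e)\geq-|\nabla F|\,\big|\nabla|\nabla w|^2\big|.$$
The outer inequality also holds where $\nabla w=0$, since $\Delta w=0$ there. Thus $|\nabla w|^2$ obeys the strong maximum principle. On $\partial M$ its outward derivative is $-2\,\mathrm{II}(\nabla w,\nabla w)$, so it has no positive maximum there. It tends to $1$ at infinity, and we conclude that $|\nabla w|\leq1$. This says that $Z\geq0$.

For the flux, write $\tilde g=\delta+h$ and $u=x+v$. Up to terms $O(r^{-1-2p})$, which carry no flux in the limit,
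$$-z_{,i}=2v^j_{,ji}-h_{jj,i},\qquad v^i_{,jj}=h_{ij,j}-\tfrac12h_{jj,i}+F_{,i}.$$
The field $v^j_{,ji}-v^i_{,jj}$ is the divergence of an antisymmetric tensor, so it has zero flux. Since $h=g-\delta-2(N-1)\delta$ to first order, the limiting flux of $-\nabla z$ equals that of
$$2(h_{ij,j}-h_{jj,i}+F_{,i})=2(g_{ij,j}-g_{jj,i})+2(n-1)N_{,i}+O(r^{-1-2p}).$$
By (\ref{lapse}), this is $4(n-1)\omega m+2(n-1)(n-2)\omega m$.
\end{proof}

In particular, $|Z|\leq z$, and $z\geq1$ on $\partial M$. On $\{z<1/2\}\subset G(u)$, the $u^i$ are local coordinates in which the inverse metric is $\delta^{ij}-Z^{ij}$, and $-\nabla^2u^k$ gives the Christoffel symbols. Hence on this set
\begin{equation}\label{comparable}
c|\nabla Z|\leq|\nabla^2u|\leq C|\nabla Z|,\qquad|\nabla F|\leq C|\nabla^2u|.
\end{equation}
The following estimate is better than Lemma \ref{hessian} by a factor of $\epsilon$.

\begin{lem}\label{truncated}
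There is $\epsilon_0(n)>0$ such that for $0<\epsilon\leq\epsilon_0$,
$$\int_{\{z\leq\epsilon\}}|\nabla Z|^2\,d\mu\leq C\epsilon m.$$
\end{lem}

\begin{proof}
Put $K=1/(16\epsilon)$ and $w=z-K|Z|^2$, and work on the set $\{z<1/(4K)\}$. There $\frac34z\leq w\leq z$, and $\mathcal{L}Z^{ij}=-2S^{ij}+O(|\nabla Z|^2)$ by (\ref{bochner}) and (\ref{comparable}). As $(S^{ij})\geq0$, we obtain for large $K$
$$\mathcal{L}w\leq-(2-4K|Z|)\sum_iS^{ii}+\big(C(1+K|Z|)-2K\big)|\nabla Z|^2\leq-K|\nabla Z|^2.$$
Let $\chi=(1-8Kw)_+$ on this set and $\chi=0$ elsewhere. Then $\chi$ vanishes where $z\geq1/(6K)$, so it is Lipschitz and vanishes near $\partial M$. Also $\chi\geq1/2$ on $\{z\leq\epsilon\}$, and $\chi=1+O(r^{-p})$. Since $\langle\nabla\chi,\nabla w\rangle\leq0$, integration by parts and Lemma \ref{sign} give
$$K\int\chi|\nabla Z|^2\,d\mu\leq-\int\chi\,\mathcal{L}w\,d\mu\leq-\lim_{\lambda\to\infty}\int_{S_\lambda}\partial_\nu z\,dA=2n(n-1)\omega m.$$
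\end{proof}

\begin{proof}[Proof of Theorem \ref{static}]
For $\epsilon\leq\epsilon_0/2$, let $D_\epsilon=\{\epsilon/2<z\leq\epsilon,\ N\geq1/2\}$. Choose a cutoff $\chi=\chi_1(z/\epsilon)\chi_2(N)$ that equals $1$ on $D_\epsilon$ and is supported in the compact set $\{\epsilon/4\leq z\leq2\epsilon,\ N\geq1/4\}$. By (\ref{comparable}), $|\nabla\chi|\leq C|\nabla Z|/\epsilon$. Lemmas \ref{truncated} and \ref{sobolev} therefore give
\begin{equation}\label{layers}
\int_{D_\epsilon}|\nabla^2u|^2\,dV\leq C\epsilon m,\qquad\vol(D_\epsilon)\leq C(m/\epsilon)^{\frac n{n-2}}.
\end{equation}

As in Section \ref{secmain}, it suffices to take $\theta$ small and to bound $\sigma(A)$, where $A$ is a set of finite measure on which $\int_\gamma|\nabla^2u|\,dt>\theta$. Stop each geodesic when this integral reaches $\theta$. By Lemma \ref{straight} and (\ref{comparable}), we obtain a beam that lies in $\{z\leq C_1\theta,\ N\geq1/2\}$, with $C_1=C_1(n)$. Since $\frac{n+2}{n-1}\leq\frac52$, Lemma \ref{beam} gives $\int\rho^{5/2}\,dV\leq C\sigma(A)^{n/(n-1)}$. By (\ref{layers}) and H\"older's inequality with exponents $2$, $10$, and $5/2$,
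$$\int_{D_\epsilon}|\nabla^2u|\,\rho\,dV\leq C\epsilon\left(\frac m\epsilon\right)^{\frac{3n-5}{5(n-2)}}\sigma(A)^{\frac{2n}{5(n-1)}}.$$
The total power of $\epsilon$ is positive for every $n\geq3$. Where $z=0$ we have $\nabla Z=0$, because $Z\geq0$, and hence $\nabla^2u=0$. Summing over $\epsilon=2^{-j}C_1\theta$, $j\geq0$, we find that
$$\theta\,\sigma(A)=\int_M|\nabla^2u|\,\rho\,dV\leq C\theta\left(\frac m\theta\right)^{\frac{3n-5}{5(n-2)}}\sigma(A)^{\frac{2n}{5(n-1)}}.$$
Since $1-\frac{2n}{5(n-1)}=\frac{3n-5}{5(n-1)}$, this gives $\sigma(A)\leq C(m/\theta)^{(n-1)/(n-2)}$.
\end{proof}

\appendix
\section{The Hessian estimate}

We prove Lemma \ref{hessian} by the method of Wang and Zhang \cite{WZ}, who work with harmonic asymptotics. Let $a\in\rr^n$ have length $\epsilon$, a small constant depending only on $n$. Put
$$W_0=\sqrt{1+\epsilon^2},\qquad e=a/W_0,\qquad b^{ij}=\delta^{ij}-e^ie^j.$$
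Thus $b$ is the inverse of the flat metric $\delta+a\otimes a$.

\begin{lem}\label{graph}
There is a smooth solution $w$ on $M$ of the minimal graph equation
$$\mathcal{M}w:=\left(g^{ij}-\frac{\nabla^iw\,\nabla^jw}{1+|\nabla w|^2}\right)\nabla^2_{ij}w=0$$
such that $w-a\cdot x$ in $E$, and $w$ in the other ends, are $O(r^{1-p})$ in weighted $C^{3,\alpha}$. It is bounded outside $E$. The estimates in $E$ and the bound for $|w|$ elsewhere depend only on $n$, $p$, and the decay constants of $g$ in $E$.
\end{lem}

\begin{proof}
Since $1-p>2-n$ is not an integer, the constant coefficient equation $b^{ij}\partial_{ij}v_0=b^{ij}\Gamma^k_{ij}a_k$ has a solution $v_0=O_2(r^{1-p})$ near infinity in $E$; see \cite{Bar}. Then $\ell=a\cdot x+v_0$ satisfies $\mathcal{M}\ell=O(r^{-1-2p})$. Take $r_0$ so large that $|\ell|\leq2\epsilon r$ and $|\nabla\ell|\leq2\epsilon$ for $r\geq r_0$. Put $\beta=p-\frac12\in(0,\frac{n-2}2)$, and
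$$B=B_0\left(\frac{r_0}r\right)^\beta,\qquad B_0=\frac{10\,\epsilon r_0}{1-2^{-\beta}},\qquad H=\frac{1+2^{-\beta}}2B_0.$$
We have $|\nabla B|\leq C\epsilon$, so we may fix $\epsilon=\epsilon(n)$ with $|\nabla(\ell\pm B)|^2\leq1/8$. Since $\beta+2-n<-1/2$, we obtain on $\{r\geq r_0\}$, for large $r_0$,
$$\pm\mathcal{M}(\ell\pm B)\leq-\frac\beta4\frac B{r^2}+O(Br^{-2-p})+O(r^{-2-2\beta})<0.$$
Moreover, $B\pm\ell>H$ at $r=r_0$ and $B\pm\ell<H$ at $r=2r_0$. The same holds in the other ends with $\ell=0$, if we keep $B_0$ and $H$ and use a sufficiently large inner radius in place of $r_0$. Define $w^+$ to be $H$ on the compact core, $\min(H,\ell+B)$ between the inner radius and its double, and $\ell+B$ beyond. This is a continuous supersolution on $M$. Define a subsolution $w^-$ in the same way from $-H$ and $\ell-B$.

Large coordinate spheres are mean convex. So the Dirichlet problem for $\mathcal{M}$ with data $\ell$ is solvable on the compact domains that they bound \cite{Spr,ARS}, and the solutions lie between $w^-$ and $w^+$. By the interior gradient estimate \cite[Theorem 1.1]{Spr}, which bounds $|\nabla w|$ in terms of the oscillation of $w$ and the local geometry, a subsequence converges to a solution $w$ on $M$ with $w^-\leq w\leq w^+$.

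On balls of radius $r/2$ in the ends, the rescaled function $w/r$ is bounded. The gradient estimate and elliptic regularity bound it in $C^{3,\alpha}$. Then $v=w-a\cdot x$ solves a uniformly elliptic linear equation whose right side is $O(r^{-1-p})$ in weighted $C^{1,\alpha}$. Since $|v|=O(r^{1-p})$, the Schauder estimates give the stated decay. The other ends are treated likewise, with $a=0$. The constants $r_0$ and $H$, and the estimates in $E$, involve only the geometry of $E$.
\end{proof}

\begin{lem}\label{graphmass}
Let $W=\sqrt{1+|\nabla w|^2}$ and $\hat g=(W_0/W)^{\frac2{n-1}}(g+dw\otimes dw)$. After a linear change of coordinates in each end, $\hat g$ is complete and asymptotically flat, with mass $W_0m$ in $E$. Its scalar curvature $\hat R$ is nonnegative, and $\hat R\geq c|\nabla^2w|^2$ where $|\nabla w|\leq1$.
\end{lem}

\begin{proof}
Let $\bar g=g+dw\otimes dw$ be the metric of the graph of $w$ in $M\times\rr$. Let $\nu$ be its normal and $\mathrm{II}=\nabla^2w/W$ its second fundamental form. The Gauss and Jacobi equations are
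$$R_{\bar g}=R_g-2\ric(\nu,\nu)-|\mathrm{II}|^2,\qquad\Delta_{\bar g}W^{-1}+\left(|\mathrm{II}|^2+\ric(\nu,\nu)\right)W^{-1}=0.$$
Eliminating the Ricci term as in \cite{SY81}, and using the conformal change formula, we obtain
$$\hat R=\left(\frac W{W_0}\right)^{\frac2{n-1}}\left(R_g+|\mathrm{II}|_{\bar g}^2+\frac n{n-1}|d\log W|_{\bar g}^2\right).$$
This is integrable because $2p+2>n$, and only the value of the mass remains to be checked.

Write $g=\delta+h$ and $w=a\cdot x+v$ in $E$, and let an index $e$ denote contraction with the vector $e$. Up to $O_1(r^{-2p})$, the difference $\hat g-(\delta+a\otimes a)$ equals
$$k=h+(a\otimes dv+dv\otimes a)-\frac{2\xi}{n-1}(\delta+a\otimes a),\qquad\xi=\frac{a\cdot\partial v}{W_0^2}-\frac12h_{ee}.$$
The flat metric $\delta+a\otimes a$ has volume form $W_0\,dx$. Since $\hat R$ is integrable, the mass of $\hat g$ can be computed on the spheres $S_\lambda$. It equals $W_0/(2(n-1)\omega)$ times the limiting Euclidean flux of
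$$X^i=b^{ij}b^{ls}(k_{js,l}-k_{ls,j}).$$
We may discard terms $O(r^{-1-2p})$ and divergences of antisymmetric tensors. In particular, for a constant vector $q$ and a vector field $P$, we may replace $(q\cdot\partial)P$ by $q\Div P$. Let $P=b\,\partial v$. The second term of $k$ contributes $(ba)\Div P-((ba)\cdot\partial)P$, which we discard. The third contributes
$$2b\,\partial\xi=2W_0^{-2}(a\cdot\partial)P-b\,\partial h_{ee}.$$
The equation $\mathcal{M}w=0$ gives $\Div P=b^{ls}\Gamma^j_{ls}a_j+O(r^{-1-2p})$. So $X^i$ may be replaced by
\begin{align*}
&b^{ij}b^{ls}(h_{js,l}-h_{ls,j})+e^ib^{ls}(2h_{es,l}-h_{ls,e})-b^{ij}h_{ee,j}\\
&\qquad=h_{il,l}-h_{ll,i}+\partial_l(e^ih_{el}-e^lh_{ei}),
\end{align*}
whose limiting flux is $2(n-1)\omega m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hessian}]
Let $\kappa=4(n-1)/(n-2)$. Since $\hat R\geq0$, for each $\tau\geq0$ there is a positive solution of $\kappa\Delta_{\hat g}\phi_\tau=\hat R\phi_\tau$ with $\phi_\tau-1$ in $E$, and $\phi_\tau-\tau$ in the other ends, of order $O(r^{-p})$ in weighted $C^{2,\alpha}$. Let $\Phi_\tau$ be the limiting flux of its $\hat g$-gradient in $E$, which is an affine function of $\tau$. For $\tau>0$, the metric $\phi_\tau^{4/(n-2)}\hat g$ is complete, asymptotically flat, and scalar-flat. Its mass in $E$ is
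$$W_0m-\frac{2\Phi_\tau}{(n-2)\omega},$$
and this is nonnegative by Theorem \ref{pmt}. Letting $\tau\to0$ and integrating by parts, we get
$$\int_M\left(\kappa|d\phi_0|_{\hat g}^2+\hat R\phi_0^2\right)dV_{\hat g}=\kappa\Phi_0\leq2(n-1)\omega W_0m.$$
Now take $a$ to be $\epsilon$ times the $i$-th coordinate vector, and set $u^i=w/\epsilon$ and $\varphi^i=\phi_0$. On $\{|Y|<1/2\}$ we have $\varphi^i>1/2$ and $|\nabla w|\leq2\epsilon$. There $\hat g$ is uniformly equivalent to $g$, and $\hat R\geq c|\nabla^2u^i|^2$. Summing over $i$ gives the integral estimate. The remaining assertions follow from Lemma \ref{graph}.
\end{proof}

\begin{thebibliography}{BKKS22}

\bibitem[ARS16]{ARS} A.~Aiolfi, J.~Ripoll, and M.~Soret. The Dirichlet problem for the minimal hypersurface equation on arbitrary domains of a Riemannian manifold. \emph{Manuscripta Math.} 149, 2016.

\bibitem[Bar86]{Bar} R.~Bartnik. The mass of an asymptotically flat manifold. \emph{Comm. Pure Appl. Math.} 39, 1986.

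\bibitem[BF23]{BF} S.~Borghini and M.~Fogagnolo. Comparison geometry for substatic manifolds and a weighted isoperimetric inequality. arXiv:2307.14618.

\bibitem[BKKS22]{BKKS} H.~Bray, D.~Kazaras, M.~Khuri, and D.~Stern. Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds. \emph{J. Geom. Anal.} 32, 2022.

\bibitem[Bra01]{Bray} H.~Bray. Proof of the Riemannian Penrose inequality using the positive mass theorem. \emph{J. Differential Geom.} 59, 2001.

\bibitem[Bri59]{Bri} D.~Brill. On the positive definite mass of the Bondi--Weber--Wheeler time-symmetric gravitational waves. \emph{Ann. Physics} 7, 1959.

\bibitem[BW26]{BW} S.~Brendle and Y.~Wang. A dimension descent scheme for the positive mass theorem in arbitrary dimension. arXiv:2604.08473.

\bibitem[Col96]{Col} T.~Colding. Shape of manifolds with positive Ricci curvature. \emph{Invent. Math.} 124, 1996.

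\bibitem[DS25]{DS} C.~Dong and A.~Song. Stability of Euclidean 3-space for the positive mass theorem. \emph{Invent. Math.} 239, 2025.

\bibitem[HI01]{HI} G.~Huisken and T.~Ilmanen. The inverse mean curvature flow and the Riemannian Penrose inequality. \emph{J. Differential Geom.} 59, 2001.

\bibitem[KKL21]{KKL} D.~Kazaras, M.~Khuri, and D.~Lee. Stability of the positive mass theorem under Ricci curvature lower bounds. arXiv:2111.05202.

\bibitem[KWW26]{KWW} M.~Khuri, J.~Wang, and J.~Wang. Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities. arXiv:2606.23529.

\bibitem[Lee09]{Lee} D.~Lee. On the near-equality case of the Positive Mass Theorem. \emph{Duke Math. J.} 148, 2009. (Numbering as in the arXiv version of May 2007.)

\bibitem[LS14]{LS} D.~Lee and C.~Sormani. Stability of the positive mass theorem for rotationally symmetric Riemannian manifolds. \emph{J. Reine Angew. Math.} 686, 2014.

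\bibitem[Ser18]{Ser18} D.~Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35, 2018.

\bibitem[Ser19]{Ser19} D.~Serre. Compensated integrability. Applications to the Vlasov--Poisson equation and other models of mathematical physics. \emph{J. Math. Pures Appl.} 127, 2019.

\bibitem[Sor26]{Sor} C.~Sormani. Geometric stability of the Schoen--Yau zero mass theorem. arXiv:2604.17599.

\bibitem[Spr07]{Spr} J.~Spruck. Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\rr$. \emph{Pure Appl. Math. Q.} 3, 2007.

\bibitem[SY79]{SY79} R.~Schoen and S.-T.~Yau. On the proof of the positive mass conjecture in general relativity. \emph{Comm. Math. Phys.} 65, 1979.

\bibitem[SY81]{SY81} R.~Schoen and S.-T.~Yau. Proof of the positive mass theorem. II. \emph{Comm. Math. Phys.} 79, 1981.

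\bibitem[Wan26]{ZW} Z.~Wang. A critical density estimate for the Vlasov--Poisson system: energy conservation and moment propagation. arXiv:2607.26840.

\bibitem[Wit81]{Wit} E.~Witten. A new proof of the positive energy theorem. \emph{Comm. Math. Phys.} 80, 1981.

\bibitem[WZ26]{WZ} G.~Wang and Y.~Zhang. Stability of the Riemannian positive mass theorem in all dimensions. arXiv:2609.01540.

\bibitem[YL20]{YL} R.-Q.~Yang and H.~L\"u. Universal bounds on the size of a black hole. arXiv:2001.00027.

\end{thebibliography}

\end{document}
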